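\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[capitalize]{cleveref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\res}{\!\upharpoonright\!}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{question}[thm]{Question}

\begin{document}
\title[No strongly universal equivalence relations]{On the non-existence of strongly universal countable Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thomas asked whether a countable Borel equivalence relation can remain universal on every conull set for some probability measure, and he showed that Martin's conjecture implies that it cannot. We prove this in ZFC: every essentially countable Borel equivalence relation fails to be even weakly universal on some conull set. More precisely, there is a finitely generated group whose mixing actions admit only trivial homomorphisms into the restricted relation. We also show that no free action of a locally compact Polish group is weakly universal. The proofs use no superrigidity. They rest on a counting estimate for random graphs and on Osajda's embedding theorem.
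\end{abstract}

\maketitle

\section{Introduction}

Many of the known lower bounds in the Borel reducibility hierarchy are proved with the help of a probability measure. A bound obtained in this way persists when any null set is discarded. It is therefore a basic question which levels of the hierarchy can be certified by a measure.

\begin{dfn}
Let $F$ and $E$ be Borel equivalence relations on standard Borel spaces $Z$ and $X$. A Borel map $f\colon Z\to X$ is a {\bf homomorphism} from $F$ to $E$ if $zFz'$ implies $f(z)Ef(z')$. It is a {\bf reduction} if the converse implication holds as well, and we write $F\leq_B E$ when a reduction exists. For $F$ with countable classes, a {\bf weak reduction} is a homomorphism under which every $E$-class has countable preimage.
\end{dfn}

A Borel equivalence relation is {\bf countable} if its classes are countable, and {\bf essentially countable} if it reduces to a countable one. We call an essentially countable $E$ {\bf universal} if every countable Borel equivalence relation reduces to $E$, and {\bf weakly universal} if every one weakly reduces to $E$. Universal relations are weakly universal. The standard example is the relation $E_\infty$ given by the shift of the free group $F_2$ on $2^{F_2}$ \cite{DJK}. When a Polish group $G$ acts in a Borel way on $X$, we call $X$ a {\bf Borel $G$-space} and write $E^G_X$ for the orbit equivalence relation.

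Kechris \cite{K92} proved that $E^G_X$ is essentially countable whenever $G$ is locally compact. Kechris, Malicki, Panagiotopoulos and Zielinski \cite{KMPZ} obtained a converse for isometry groups of separable locally compact metric spaces. Their proof constructs a free measure preserving action, whose invariant measure certifies, by a theorem of Feldman and Ramsay \cite{FR}, that the orbit equivalence relation is not essentially countable. We do not pursue that converse here. Our subject is the other side of the same boundary: can a measure certify that a relation lies at the very top of the essentially countable ones? This was asked by Thomas \cite{Th1}; see also \cite{MSS} and \cite{K24}.

\begin{prob}\label{Problem}
Is there a {\bf strongly universal} relation? That is, is there a countable Borel equivalence relation $E$, with an invariant ergodic probability measure $\mu$, such that $E\res Y$ is universal for every $\mu$-conull Borel set $Y$?
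\end{prob}

The closest earlier results known to us are the following.
\begin{enumerate}
\item[(i)] \cite{Th1} No free action of a countable group is universal. The proof uses Popa's cocycle superrigidity theorem \cite{Po}.
\item[(ii)] \cite{Th2} If Martin's conjecture on Turing invariant functions holds, then for every probability measure, every countable Borel equivalence relation fails to be weakly universal on some conull set.
\item[(iii)] \cite{Ma} The analogue of Problem \ref{Problem} for Marks's stronger notion of \emph{uniform} universality has a negative answer.
\end{enumerate}
For Baire category the corresponding question is settled by generic hyperfiniteness; see \cite[Section 12]{KM}.

We answer Problem \ref{Problem} in the negative, and we obtain the conclusion of (ii) without Martin's conjecture. In fact we prove more. Below, a {\bf pmp action} is a Borel action on a standard Borel space that preserves a given Borel probability measure.

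\begin{dfn}
A countably infinite group $H$ is {\bf orthogonal} to a Borel equivalence relation $E$ if both of the following hold.
\begin{enumerate}
\item For every mixing pmp action of $H$ on $(Z,\nu)$, each homomorphism from $E^H_Z$ to $E$ sends a conull set into a single $E$-class.
\item There is no free pmp action of $H$ whose orbit equivalence relation weakly reduces to $E$.
\end{enumerate}
\end{dfn}

If some group is orthogonal to $E$, then $E$ is not weakly universal, as one sees by applying (2) to the free part of a Bernoulli shift.

\begin{thm}\label{T:1}
Let $E$ be an essentially countable Borel equivalence relation on $X$, and let $\mu$ be any Borel probability measure on $X$. Then there are an $E$-invariant $\mu$-conull Borel set $Y$ and a finitely generated group which is orthogonal to $E\res Y$. In particular, $E\res Y$ is not weakly universal.
\end{thm}

The theorem applies to all Borel actions of locally compact Polish groups. For free actions no null set has to be removed. This extends (i) from countable to locally compact groups.

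\begin{thm}\label{T:2}
For every locally compact Polish group $G$ there is a finitely generated group which is orthogonal to $E^G_X$ for all free Borel $G$-spaces $X$. In particular, no free Borel action of $G$ is weakly universal.
\end{thm}

Both theorems come from a comparison of two counts. A graph of bounded degree has only exponentially many connected subgraphs of a given size through a given vertex, while there are superexponentially many graphs of bounded degree of that size. Consequently, a large random graph is unlikely to be visible from a $\mu$-typical point of $X$, even partially or after some folding. We place a sequence of such graphs in a Cayley graph. In a pmp action of the resulting group, every point sees all of them, and a non-trivial homomorphism must carry large parts of them along.

The idea of combining this comparison with Osajda's theorem is due to Bonnet, Geniet, Tessera and Thomass\'e \cite{BGTT}, who used it to construct a group of infinite twin-width. Groups containing prescribed large graphs go back to Gromov \cite{Gr}. What we need in addition is a form of the estimate that averages over the root and tolerates both deletions and identifications.

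We prove \cref{T:1} in \cref{S:1} and \cref{T:2} in \cref{S:2}. In \cref{S:App} we give applications to free actions of arbitrary Polish groups, to measured group theory, and to Turing invariant functions.

\section{Proof of \cref{T:1}}\label{S:1}

{\bf (A)} Graphs are simple and undirected. For a group $H$ with a finite symmetric generating set $S$, the Cayley graph $\mathrm{Cay}(H,S)$ has edges $\{h,sh\}$ with $s\in S$. Besides standard descriptive set theory \cite{K95} and the Feldman--Moore theorem \cite{FM}, the proof uses only the following result.

\begin{thm}[{Osajda \cite{Os}}]\label{T:Os}
Let $(\Xi_j)$ be a sequence of finite connected graphs of uniformly bounded degree. Suppose that their girths are finite and tend to infinity, and that $\sup_j \mathrm{diam}(\Xi_j)/\mathrm{girth}(\Xi_j)<\infty$. Then there is a group $H$ with a finite symmetric generating set $S$ such that infinitely many of the $\Xi_j$ embed isometrically into $\mathrm{Cay}(H,S)$.
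\end{thm}

We now make precise what it means for a finite graph to be visible from a point. Let $\Theta$ be a graph with $N$ vertices, let $\cG$ be another graph, and let $\eta>0$. A {\bf core} of $\Theta$ is a non-empty connected subgraph, not necessarily induced, in which every vertex has degree at least $3$. An {\bf $\eta$-folding} of $\Theta$ into $\cG$ is a map $\varphi$ from the vertices of some core of $\Theta$ to the vertices of $\cG$ such that:
\begin{enumerate}
\item the ends of each edge of the core are sent to vertices which are equal or adjacent;
\item each fiber of $\varphi$ has at most $\eta N$ elements.
\end{enumerate}
The image of a folding is a connected subset of $\cG$. Put
\[
B_\eta(\Theta,\cG)=\{x\mid x\text{ is in the image of some $\eta$-folding of $\Theta$ into $\cG$}\}.
\]
If $\cG$ is a locally finite Borel graph, this set is Borel by the Lusin--Novikov theorem. It can only shrink when edges are deleted from $\Theta$.

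\medskip
{\bf (B)} Let $R_N$ be the random graph on $\{1,\dots,N\}$ in which each edge is present independently with probability $p=10/N$.

\begin{lem}\label{L:count}
For every $D\in\NN$ there are $\eta>0$ and numbers $\varepsilon_N\to0$ such that, for every graph $\cG$ of maximum degree at most $D$ and every vertex $x$ of $\cG$,
\[
\mathbb{P}\big(x\in B_\eta(R_N,\cG)\big)\leq\varepsilon_N .
\]
\end{lem}

\begin{proof}
Put $C=2(D+1)^2e^{10D+11}$ and $\eta=(2C)^{-2}$. Fix $k\geq1$. We bound the probability that there is an $\eta$-folding $\varphi$ whose domain $A$ has $k$ elements and whose image $P$ contains $x$.

The set $P$ is connected and has at most $k$ elements. By traversing a spanning tree, we see that it is the set of vertices visited by a walk of $2k$ steps from $x$, with pauses allowed. So there are at most $(D+1)^{2k}$ possibilities for $P$. Given $P$, there are at most $2^k$ possibilities for the fiber sizes $(n_v)_{v\in P}$, which are positive integers with sum $k$. Given these sizes, the number of pairs $(A,\varphi)$ is at most
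\begin{equation}\label{E:number}
\frac{N^k}{\prod_v n_v!}\leq\prod_{v\in P}\Big(\frac{eN}{n_v}\Big)^{n_v}.
\end{equation}

Fix such a pair $(A,\varphi)$. Call a two-element set $\{a,b\}\subseteq A$ \emph{admissible} if $\varphi(a)$ and $\varphi(b)$ are equal or adjacent. If $\varphi$ is a folding, then $R_N$ contains a set $F$ of admissible edges with $\deg_F(a)\geq3$ for every $a\in A$. Put
\[
\lambda_a=\big(N/n_{\varphi(a)}\big)^{1/2}\geq1 .
\]
For each such $F$ we have
\[
\mathbb{P}(F\subseteq R_N)=p^{|F|}\leq p^{|F|}\prod_{a\in A}\lambda_a^{\deg_F(a)-3}
=\prod_{a\in A}\lambda_a^{-3}\prod_{\{a,b\}\in F}p\lambda_a\lambda_b .
\]
We sum the right-hand side over \emph{all} sets $F$ of admissible pairs and use $1+t\leq e^t$. It follows that $\varphi$ is a folding with probability at most
\[
\prod_{a\in A}\lambda_a^{-3}\cdot\exp\Big(p\sum_{\{a,b\}\text{ admissible}}\lambda_a\lambda_b\Big).
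\]
Letting $(u,v)$ range over the ordered pairs of equal or adjacent vertices of $P$, we get
\[
\sum_{\{a,b\}\text{ admissible}}\lambda_a\lambda_b\leq N\sum_{(u,v)}\sqrt{n_un_v}\leq N\sum_{(u,v)}\frac{n_u+n_v}{2}\leq N(D+1)k .
\]
So the probability that $\varphi$ is a folding is at most
\begin{equation}\label{E:prob}
e^{10(D+1)k}\prod_{v\in P}\Big(\frac{n_v}{N}\Big)^{3n_v/2}.
\end{equation}

The product of \eqref{E:number} and \eqref{E:prob} equals $e^{(10D+11)k}\prod_v(n_v/N)^{n_v/2}$, and $n_v\leq\min\{k,\eta N\}$ for every $v$. Summing over $P$, over the fiber sizes and over $k$, we obtain
\[
\mathbb{P}\big(x\in B_\eta(R_N,\cG)\big)\leq\varepsilon_N:=\sum_{k\geq1}\Big(C\min\{k/N,\eta\}^{1/2}\Big)^k .
\]
The $k$-th term is at most $2^{-k}$ and tends to $0$ as $N\to\infty$. Hence $\varepsilon_N\to0$.
\end{proof}

\medskip
{\bf (C)} Next we put suitable samples of $R_N$ into a group.

\begin{pro}\label{P:group}
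For each $m\geq1$, let $\cG_m$ be a Borel graph of bounded degree on a standard Borel space with a Borel probability measure $\mu_m$. Then there are numbers $\eta_m>0$, a group $H$ with a finite symmetric generating set $S$, and finite subgraphs $\Theta_1,\Theta_2,\dots$ of $\mathrm{Cay}(H,S)$ such that:
\begin{enumerate}
\item $\Theta_j$ has $N_j$ vertices, at least $3N_j$ edges and maximum degree at most $1000$, where $N_j\to\infty$;
\item $\mu_m\big(B_{\eta_m}(\Theta_j,\cG_m)\big)\leq2^{-j}$ whenever $m\leq j$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\eta_m$ be given by Lemma \ref{L:count} for the maximum degree of $\cG_m$. Fix $j$, let $N$ be large, and put $g=\lfloor\frac12\log_{10}N\rfloor$. We claim that with positive probability $R_N$ has all of the following properties.
\begin{enumerate}
\item[(a)] $\mu_m\big(B_{\eta_m}(R_N,\cG_m)\big)\leq2^{-j}$ for all $m\leq j$.
\item[(b)] There are at least $4N$ edges.
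\item[(c)] There are at most $N/2$ cycles of length less than $g$.
\item[(d)] At most $N/2$ edges have an end of degree greater than $1000$.
\end{enumerate}
By Lemma \ref{L:count} and Fubini's theorem, the expectation of each measure in (a) tends to $0$ as $N\to\infty$. So the probability of (a) tends to $1$. The number of edges has mean $5(N-1)$ and variance at most $5N$, so the same is true of (b). It is also true of (c), since the expected number of cycles in question is at most $\sum_{\ell<g}10^\ell\leq\sqrt N$. Finally, given that an edge is present, each of its ends meets at least $1000$ further edges with probability at most $10/1000$, by Markov's inequality. The expected number of edges in (d) is thus at most $N/10$, and (d) has probability at least $4/5$. This proves the claim.

Take such a graph with $N=N_j\geq j$. Delete the edges in (d) and one edge from each cycle in (c). The resulting graph $\Theta_j$ satisfies (1) and (2), and its girth is at least $g$.

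To apply \cref{T:Os} we must also control the diameter. Let $L$ be a maximal set of vertices whose pairwise distances in $\Theta_j$ are at least $g$, with infinite distances allowed. Form $\Xi_j$ by attaching to $\Theta_j$ a rooted binary tree of depth at most $\lceil\log_2N\rceil$, whose set of leaves is $L$ and whose other vertices are new. If $|L|=1$, nothing is attached. Every vertex of $\Theta_j$ is at distance less than $g$ from $L$. So $\Xi_j$ is connected, and for $N$ large
\[
\mathrm{diam}(\Xi_j)\leq2g+2\lceil\log_2N\rceil\leq30g .
\]
A cycle of $\Xi_j$ that is not a cycle of $\Theta_j$ contains a path in $\Theta_j$ between two distinct points of $L$. Hence $\mathrm{girth}(\Xi_j)\geq g$. The girth is finite by (1), and the maximum degree of $\Xi_j$ is at most $1001$.

By \cref{T:Os}, infinitely many of the $\Xi_j$ are subgraphs of a single Cayley graph, and so are the corresponding $\Theta_j$. Passing to this subsequence and renumbering preserves (1) and (2).
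\end{proof}

\medskip
{\bf (D)} Let a countably infinite group $H$ have a pmp action on $(Z,\nu)$, and let $X$ be a standard Borel space. We call a Borel map $f\colon Z\to X$ {\bf diffuse} if
\[
q_f(h):=\nu\{z\mid f(hz)=f(z)\}
\]
tends to $0$ as $h$ leaves the finite subsets of $H$.

\begin{lem}\label{L:diffuse}
Let $E$ be a countable Borel equivalence relation on $X$. If no pmp action of $H$ admits a diffuse homomorphism to $E$, then $H$ is orthogonal to $E$.
\end{lem}

\begin{proof}
Let $f$ be a homomorphism from $E^H_Z$ to $E$, and let $\delta>0$.

Suppose first that the action is mixing. If $f_*\nu$ has an atom $x$, then the preimage of the class of $x$ is invariant and non-null, so it is conull. If there is no atom, partition $Z$ into finitely many sets $Z_i$ of measure at most $\delta$, each the preimage of a Borel subset of $X$. By mixing,
\[
q_f(h)\leq\sum_i\nu(Z_i\cap h^{-1}Z_i)\longrightarrow\sum_i\nu(Z_i)^2\leq\delta .
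\]
So in that case $f$ is diffuse, contrary to the hypothesis.

Suppose next that the action is free and that $f$ is a weak reduction. By the Lusin--Novikov theorem there are $n\in\NN$ and a Borel set $Z'$ with $\nu(Z')>1-\delta$ on which $f$ is at most $n$-to-one. By freeness,
\[
\sum_{h\in H}\nu\{z\mid hz\in Z'\text{ and }f(hz)=f(z)\}\leq n .
\]
The terms of this sum tend to $0$, so $\limsup_hq_f(h)\leq\delta$. Again $f$ is diffuse, a contradiction.
\end{proof}

The next lemma says that a diffuse map makes the graphs $\Theta_j$ visible from a fixed proportion of its values.

\begin{lem}\label{L:visible}
Let $H$, $S$ and $(\Theta_j)$ satisfy (1) of Proposition \ref{P:group}. Let $H$ have a pmp action on $(Z,\nu)$, let $f\colon Z\to X$ be diffuse, and let $\cG$ be a locally finite Borel graph on $X$. Suppose that the set
\[
Z_0=\{z\mid f(sz)\text{ is equal or $\cG$-adjacent to }f(z)\text{ for all }s\in S\}
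\]
has measure greater than $1-1/4000$. Then for every $\eta>0$ and all sufficiently large $j$,
\[
\nu\{z\mid f(z)\in B_\eta(\Theta_j,\cG)\}\geq1/4000 .
\]
\end{lem}

\begin{proof}
Write $T\subseteq H$ for the vertex set of $\Theta_j$, and put $N=N_j$. Call $t\in T$ \emph{bad for $z$} if at least one of the following holds:
\begin{enumerate}
\item[(a)] $tz\notin Z_0$;
\item[(b)] $f(t'z)=f(tz)$ for more than $\eta N$ elements $t'\in T$;
\item[(c)] $f(tz)\in B_\eta(\Theta_j,\cG)$.
\end{enumerate}
We compute expectations with respect to $\nu$. By invariance, the expected proportion of $t\in T$ satisfying (a) is less than $1/4000$. For any $\delta>0$, the expected proportion satisfying (b) is at most
\[
\frac{1}{\eta N^2}\sum_{t,t'\in T}q_f(t't^{-1})\leq\frac{\delta}{\eta}+\frac{|\{h\mid q_f(h)>\delta\}|}{\eta N}.
\]
Since $f$ is diffuse, this proportion is less than $1/4000$ for all large $j$.

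Suppose that the conclusion fails for such a $j$. Then the expected proportion satisfying (c) is also less than $1/4000$. So there is a point $z$ for which fewer than $N/1000$ vertices are bad. Remove the bad vertices from $\Theta_j$. Fewer than $N$ edges are lost, so more than $2N$ remain. Now keep removing vertices of degree at most $2$ for as long as possible. This destroys at most $2N$ edges, so a non-empty graph of minimum degree at least $3$ is left. Any of its components is a core of $\Theta_j$ without bad vertices.

On this core put $\varphi(t)=f(tz)$. Each edge has the form $\{t,st\}$ with $s\in S$, and (a) and (b) fail at every vertex. Therefore $\varphi$ is an $\eta$-folding of $\Theta_j$ into $\cG$, and its image lies in $B_\eta(\Theta_j,\cG)$. This is impossible, because (c) fails at every vertex of the core.
\end{proof}

\medskip
{\bf (E)} We can now complete the argument.

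\begin{proof}[Proof of \cref{T:1}]
A group orthogonal to $E'$ is orthogonal to every relation that reduces to $E'$. We may therefore push $\mu$ forward along a reduction, find $Y$ in the target, and pull it back. So assume that $E$ is countable. By \cite{FM}, $E$ is induced by a Borel action of a countable group $\Gamma=\{\gamma_1,\gamma_2,\dots\}$. Put
\[
\mu'=\sum_{n\geq1}2^{-n}(\gamma_n)_*\mu .
\]
Every $\mu'$-null Borel set has $\mu$-null saturation. Let $\cG_m$ be the graph on $X$ which joins distinct points $x$ and $y$ when $y=\gamma_n^{\pm1}x$ for some $n\leq m$. These Borel graphs have bounded degree and increase with $m$. Any two distinct $E$-related points are adjacent in some $\cG_m$.

Apply Proposition \ref{P:group} to the graphs $\cG_m$, with $\mu_m=\mu'$ for all $m$. Write $B_{m,j}=B_{\eta_m}(\Theta_j,\cG_m)$. By the Borel--Cantelli lemma, the set
\[
M=\bigcup_m\ \bigcap_k\ \bigcup_{j\geq k}B_{m,j}
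\]
is $\mu'$-null. Thus $Y=X\setminus\Gamma M$ is an invariant $\mu$-conull Borel set.

We claim that the group $H$ given by the proposition is orthogonal to $E\res Y$. Otherwise, by Lemma \ref{L:diffuse}, some pmp action of $H$ on a space $(Z,\nu)$ has a diffuse homomorphism $f$ to $E\res Y$. Since $S$ is finite, we can fix $m$ so large that $\cG_m$ satisfies the hypothesis of Lemma \ref{L:visible}. Then
\[
\nu\big(f^{-1}(B_{m,j})\big)\geq1/4000\quad\text{for all large }j .
\]
Hence there is a point $z$ with $f(z)\in B_{m,j}$ for infinitely many $j$. This means that $f(z)\in M$, whereas $f$ takes its values in $Y$.
\end{proof}

\section{Proof of \cref{T:2}}\label{S:2}

{\bf (A)} We use the following form of the theorem on countable sections.

\begin{thm}[{Kechris \cite{K92}}]\label{T:K}
Let $G$ be a locally compact Polish group and let $X$ be a Borel $G$-space. Then there are a Borel set $C\subseteq X$ meeting every orbit and a neighborhood $V$ of $1$ in $G$ such that $Vc\cap C=\{c\}$ for every $c\in C$.
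\end{thm}

The set $C$ meets each orbit in a countable set, and $E^G_X$ is Borel. So the Lusin--Novikov theorem gives a reduction of $E^G_X$ to the countable Borel equivalence relation $E^G_X\res C$.

When the action is free, each class of $E^G_X\res C$ can be drawn inside a net in $G$, with any chosen point of the class placed at the identity. This will allow us to use point masses in Proposition \ref{P:group}.

\medskip
{\bf (B)} Fix a decreasing neighborhood basis $(U_m)$ at $1$ consisting of symmetric, relatively compact open sets. Fix also an increasing sequence $(K_m)$ of compact symmetric sets with union $G$.

Let $A_m\subseteq G$ be maximal among the sets that contain $1$ and satisfy $a'a^{-1}\notin U_m$ for all distinct elements $a,a'$. Then $G=U_mA_m$. Choose a map $\pi_m\colon G\to A_m$ with $\pi_m(1)=1$ and $g\in U_m\pi_m(g)$ for all $g$. Let $\cH_m$ be the graph on $A_m$ which joins distinct points $a$ and $a'$ when $a'a^{-1}\in U_mK_mU_m$.

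\begin{lem}\label{L:net}
The graph $\cH_m$ is countable and has bounded degree.
\end{lem}

\begin{proof}
Let $W$ be a symmetric open neighborhood of $1$ with $W^2\subseteq U_m$. The open sets $Wa$, for $a\in A_m$, are pairwise disjoint, so $A_m$ is countable. As $a'$ ranges over the neighbors of $a$, the sets $Wa'a^{-1}$ are pairwise disjoint subsets of the relatively compact set $WU_mK_mU_m$. They all have the same positive right Haar measure as $W$, so their number is bounded independently of $a$.
\end{proof}

\begin{proof}[Proof of \cref{T:2}]
Apply Proposition \ref{P:group} to the graphs $\cH_m$, taking for $\mu_m$ the point mass at $1$. We obtain $H$, $S$, $(\Theta_j)$ and $(\eta_m)$, depending only on $G$, such that
\begin{equation}\label{E:root}
1\notin B_{\eta_m}(\Theta_j,\cH_m)\quad\text{whenever }m\leq j .
\end{equation}

Let $X$ be a free Borel $G$-space, and let $C$ and $V$ be as in \cref{T:K}. It suffices to show that $H$ is orthogonal to $E^G_X\res C$. Let $\cG_m$ be the Borel graph on $C$ which joins distinct points $c$ and $c'$ when $c'\in K_mc$.

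Suppose that $U_m^2\subseteq V$, and fix $c\in C$. By freeness we can define
\[
\iota_c\colon C\cap Gc\to A_m,\qquad\iota_c(gc)=\pi_m(g).
\]
Note that $\iota_c(c)=1$. If $\iota_c(gc)=\iota_c(g'c)$, then $g'g^{-1}\in U_m^2\subseteq V$, and so $g'c=gc$ by the choice of $V$. Thus $\iota_c$ is injective. If $gc$ and $g'c$ are adjacent in $\cG_m$, then $g'g^{-1}\in K_m$ by freeness, and hence
\[
\pi_m(g')\pi_m(g)^{-1}\in U_mK_mU_m .
\]
Thus $\iota_c$ sends edges of $\cG_m$ to edges of $\cH_m$. In particular, $\cG_m$ is locally finite.

Suppose now that $c$ is in the image of an $\eta_m$-folding $\varphi$ of $\Theta_j$ into $\cG_m$. This image is connected, so it lies in $C\cap Gc$. Then $\iota_c\circ\varphi$ is an $\eta_m$-folding of $\Theta_j$ into $\cH_m$ whose image contains $1$. In view of \eqref{E:root}, we conclude that
\begin{equation}\label{E:empty}
B_{\eta_m}(\Theta_j,\cG_m)=\emptyset\quad\text{whenever }U_m^2\subseteq V\text{ and }j\geq m .
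\end{equation}

Finally, suppose that some pmp action of $H$ has a diffuse homomorphism $f$ to $E^G_X\res C$. Since $\bigcup_mK_m=G$, we can choose $m$ so large that $U_m^2\subseteq V$ and $\cG_m$ satisfies the hypothesis of Lemma \ref{L:visible}. The conclusion of that lemma contradicts \eqref{E:empty}. So there is no such $f$, and Lemma \ref{L:diffuse} completes the proof.
\end{proof}

\section{Some applications}\label{S:App}

The Feldman--Ramsay theorem \cite{FR}, in the form stated in \cite[Theorem 2.1]{KMPZ}, says that a free pmp action of a non-locally compact Polish group is never essentially countable. Together with \cref{T:2}, it shows that the free pmp actions of all Polish groups skip the level of $E_\infty$.

\subsection*{Application 1.} Let $X$ be a free Borel $G$-space with an invariant Borel probability measure, where $G$ is any Polish group. Then $E^G_X$ is not Borel bireducible with $E_\infty$.

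\begin{proof}
If $E^G_X\leq_BE_\infty$, then $G$ is locally compact by the Feldman--Ramsay theorem. In that case $E_\infty\not\leq_BE^G_X$ by \cref{T:2}.
\end{proof}

Popa's theorem, as used in \cite{Th1}, obstructs homomorphisms out of Bernoulli shifts. Our obstruction applies to every free pmp action of $H$. It shows that no countable group contains all finitely generated groups, even in the measurable sense in which every non-amenable group contains $F_2$ \cite{GL}.

\subsection*{Application 2.} For every countable group $G$ there is a finitely generated group $H$ with the following property. If $H$ has a free pmp action on $Z$, then there is no free Borel action of $G$ on $Z$ with $E^H_Z\subseteq E^G_Z$.

\begin{proof}
Take $H$ from \cref{T:2}. If there were such an action of $G$, the identity map would be a weak reduction of $E^H_Z$ to $E^G_Z$.
\end{proof}

The last application concerns Turing equivalence $\equiv_T$ on $2^\NN$. A {\bf cone} is a set of the form $\{x\mid a\leq_Tx\}$. Martin's theorem states that every $\equiv_T$-invariant Borel set contains a cone or is disjoint from one; see \cite{MSS}. We show that a countable-to-one Turing invariant Borel function cannot take random values on a cone, and that one null set witnesses this for all such functions.

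\subsection*{Application 3.} Let $E$ be a countable Borel equivalence relation on $X$, and let $\mu$ be a Borel probability measure on $X$. There is a $\mu$-null Borel set $M$ such that every countable-to-one homomorphism from $\equiv_T$ to $E$ maps some cone into $M$.

\begin{proof}
Let $Y$ and $H$ be as in \cref{T:1}, and put $M=X\setminus Y$. Suppose that $f$ is a countable-to-one homomorphism which maps no cone into $M$. By Martin's theorem, $f^{-1}(Y)$ contains the cone above some $a$. Identify $H$ with $\NN$, and choose $b\geq_Ta$ which computes the group operations. If $z,z'\in2^H$ lie in the same orbit of the shift, then $z\oplus b\equiv_Tz'\oplus b$. So $z\mapsto f(z\oplus b)$ is a weak reduction of the shift of $H$ to $E\res Y$. Its restriction to the free part contradicts the orthogonality of $H$ to $E\res Y$.
\end{proof}

Our method depends on the cycles of the graphs $\Theta_j$, and it says nothing about relations generated by acyclic Borel graphs. We close with the corresponding question.

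\begin{question}
Is there a treeable countable Borel equivalence relation $E$, with a Borel probability measure $\mu$, such that every treeable countable Borel equivalence relation reduces to $E\res Y$ for every $\mu$-conull Borel set $Y$?
\end{question}

\begin{thebibliography}{KMPZ22}

\bibitem[BGTT22]{BGTT} \'E. Bonnet, C. Geniet, R. Tessera and S. Thomass\'e, Twin-width VII: groups, arXiv:2204.12330 (2022).

\bibitem[DJK94]{DJK} R. Dougherty, S. Jackson and A.S. Kechris, The structure of hyperfinite Borel equivalence relations, {\it Trans. Amer. Math. Soc.}, {\bf 341} (1994), 193--225.

\bibitem[FM77]{FM} J. Feldman and C.C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras, I, {\it Trans. Amer. Math. Soc.}, {\bf 234} (1977), 289--324.

\bibitem[FR85]{FR} J. Feldman and A. Ramsay, Countable sections for free actions of groups, {\it Adv. Math.}, {\bf 55} (1985), 224--227.

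\bibitem[GL09]{GL} D. Gaboriau and R. Lyons, A measurable-group-theoretic solution to von Neumann's problem, {\it Invent. Math.}, {\bf 177} (2009), 533--540.

\bibitem[Gr03]{Gr} M. Gromov, Random walk in random groups, {\it Geom. Funct. Anal.}, {\bf 13} (2003), 73--146.

\bibitem[Ke92]{K92} A.S. Kechris, Countable sections for locally compact group actions, {\it Ergodic Theory Dynam. Systems}, {\bf 12} (1992), 283--295.

\bibitem[Ke95]{K95} A.S. Kechris, {\it Classical Descriptive Set Theory}, Springer, 1995.

\bibitem[Ke24]{K24} A.S. Kechris, {\it The Theory of Countable Borel Equivalence Relations}, Cambridge Univ. Press, 2024.

\bibitem[KMPZ22]{KMPZ} A.S. Kechris, M. Malicki, A. Panagiotopoulos and J. Zielinski, On Polish groups admitting non-essentially countable actions, {\it Ergodic Theory Dynam. Systems}, {\bf 42} (2022); arXiv:1909.08110.

\bibitem[KM04]{KM} A.S. Kechris and B.D. Miller, {\it Topics in Orbit Equivalence}, Lecture Notes in Math., {\bf 1852}, Springer, 2004.

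\bibitem[Ma17]{Ma} A.S. Marks, Uniformity, universality, and computability theory, {\it J. Math. Log.}, {\bf 17} (2017), 1750003.

\bibitem[MSS16]{MSS} A.S. Marks, T.A. Slaman and J.R. Steel, Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations, in {\it Ordinal Definability and Recursion Theory: The Cabal Seminar, Vol. III}, Cambridge Univ. Press, 2016, 493--519.

\bibitem[Os20]{Os} D. Osajda, Small cancellation labellings of some infinite graphs and applications, {\it Acta Math.}, {\bf 225} (2020), 159--191.

\bibitem[Po07]{Po} S. Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups, {\it Invent. Math.}, {\bf 170} (2007), 243--295.

\bibitem[Th09a]{Th1} S. Thomas, Popa superrigidity and countable Borel equivalence relations, {\it Ann. Pure Appl. Logic}, {\bf 158} (2009), 175--189.

\bibitem[Th09b]{Th2} S. Thomas, Martin's conjecture and strong ergodicity, {\it Arch. Math. Logic}, {\bf 48} (2009), 749--759.

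\end{thebibliography}
\end{document}
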